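\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Ql}{\bar{\mathbf{Q}}_l}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Ker}{\operatorname{Ker}}
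\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\uHom}{\operatorname{\underline{Hom}}}
\newcommand{\uEnd}{\operatorname{\underline{End}}}
\newcommand{\DM}{\operatorname{\mathbf{DM}}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cont}{{\operatorname{cont}}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\by}{\xrightarrow}
\newcommand{\iso}{\by{\sim}}
\newcommand{\inj}{\hookrightarrow}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
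\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}
\title[Numerical equivalence and conservativity]{Numerical equivalence, conservativity and the $l$-adic norm residue map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the $l$-adic realisation of geometric motives is conservative over all fields of characteristic $p$ if and only if homological and numerical equivalence agree over $\bar\F_p$. This standard conjecture also implies that all Chow motives in characteristic $p$ are finite-dimensional. Over a finite field it implies the Bass--Tate conjecture, the Beilinson and Parshin conjectures in dimension $\le 3$, and the bijectivity of the $l$-adic norm residue map in degrees $\ge d-1$ in dimension $d$. The proof uses Hecke eigensheaves to produce rational equivalences.
\end{abstract}
\maketitle

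\section{Introduction}

Fix two distinct primes $p$ and $l$, and let $K$ be a field of characteristic $p$. We are concerned with three conjectures on motives over $K$ with rational coefficients:
\begin{itemize}
\item Grothendieck's standard conjecture $\rD(K)$: a numerically trivial cycle on a smooth projective $K$-variety has zero class in geometric $l$-adic cohomology;
\item the Kimura--O'Sullivan conjecture \cite{kim}: every Chow motive is \emph{finite-dimensional}, that is, the direct sum of a motive with a vanishing exterior power and of one with a vanishing symmetric power;
\item the conservativity conjecture \cite[\S 2]{ayconj}: a geometric motive in the sense of Voevodsky is zero if its $l$-adic realisation is zero.
\end{itemize}

The first is a statement on cohomology classes. The other two control cycles modulo rational equivalence, and they are usually derived from the standard conjectures together with a second hypothesis of Bloch--Beilinson type \cite{andre}. We show that no second hypothesis is needed. Write $\DM(K)$ for the category of geometric motives and $H$ for the $l$-adic realisation, taken over $\bar K$.

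\begin{thm}\label{t0} The following are equivalent.
\begin{enumerate}
\item[(i)] $\rD(\bar\F_p)$ holds.
\item[(ii)] $H$ is conservative on $\DM(\bar\F_p)$.
\item[(iii)] For every field $K$ of characteristic $p$, the functor $H$ is conservative on $\DM(K)$, every endomorphism which it kills is nilpotent, and every Chow motive over $K$ is finite-dimensional.
\end{enumerate}
\end{thm}

The substance is (i) $\Rightarrow$ (iii). For motives of abelian type, finite-dimensionality is a theorem \cite{kim}, and the relation between $\rD$ and conservativity was studied by Wildeshaus \cite{wild} and, over finite fields, by Ancona \cite{ancona}. In particular, Ancona proves the analogue of (ii) $\Rightarrow$ (i) for these motives. Further consequences of conservativity are drawn in \cite{ayconj,bocons}.

Our starting point is Kahn's paper \cite{kahn}, on the surjectivity of the map from Milnor $K$-theory to the continuous \'etale cohomology $H^n_\cont(-,\Z_l(n))$ over a finite field. Kahn asks whether this map is rationally bijective, and proves it for surfaces of abelian type. The question is part of his programme \cite{ktate}, which takes the Tate conjecture and Beilinson's conjecture (rational and numerical equivalence agree over a finite field) as two separate hypotheses. Theorem \ref{t0} has the following consequences for it.

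\begin{thm}\label{t1} Assume $\rD(\bar\F_p)$. Let $X$ be a smooth connected variety of dimension $d$ over a finite field of characteristic $p$, and let $n\ge \max(d-1,0)$.\\
a) If $X$ is projective, then $H^i(X,\Q(n))=0$ for $i\ne 2n$, and rational and numerical equivalence agree on $CH^n(X)\otimes\Q$.\\
b) In general, $H^i(X,\Q(n))=0$ for $i<n$, and for all $i$ if $n>d$. The cycle map
\[H^n(X,\Z(n))\otimes\Z_l\to H^n_\cont(X,\Z_l(n))\]
is bijective.\\
c) Let $F$ be the function field of $X$. Then $K_n^M(F)$ is torsion if $n>d$, and
\[K_n^M(F)\otimes\Z_l\iso\varinjlim_{\emptyset\ne U\subseteq X}H^n_\cont(U,\Z_l(n)).\]
\end{thm}

Weights $0$ and $1$ being classical, a) gives the conjectures of Beilinson and Parshin for $d\le 3$. The first assertion of c) is the Bass--Tate conjecture in characteristic $p$. The Tate conjecture is not assumed here. If we do assume it, all weights are reached:

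\begin{cor}\label{c0} Suppose that, for every smooth projective $X$ over a finite field of characteristic $p$ and every $n$, the order of the pole of $\zeta(X,s)$ at $s=n$ is the rank of the group of cycles of codimension $n$ modulo numerical equivalence. Then the conclusions of Theorem \ref{t1} hold for all $n\ge 0$.
\end{cor}

These results are implications between conjectures: we do not prove $\rD(\bar\F_p)$. We also need it for auxiliary varieties of large dimension, so that $\rD$ for the powers of a given $X$ would not be enough to treat $X$. Finally, Section \ref{s5} uses Frobenius in an essential way, and we do not obtain Theorem \ref{t0} in characteristic $0$.

The passage from homological to rational equivalence takes place in the next statement, which may be seen as a form of Artin's vanishing theorem for Chow groups.

\begin{thm}\label{t2} Assume $\rD(\bar\F_p)$. Let $X$ be a smooth connected projective variety of dimension $n\ge 1$ over $\bar\F_p$, and let $U$ be the complement of an effective ample divisor. There is an $N$ such that
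\[\sum_{\sigma\in\fS_N}\sgn(\sigma)^{n+1}[\Gamma_\sigma]=0\quad\text{in }CH^{nN}(U^N\times U^N)\otimes\Q,\]
where $\Gamma_\sigma$ is the graph of the permutation $\sigma$ of $U^N$.
\end{thm}

The proof runs as follows. Let $M_f$ be a nontrivial isotypic part of the motive of the cyclic cover $z^m=f$ of $X$. For independent generic $f_1,\dots,f_N$, the Chow motive $M_{f_1}\otimes\dots\otimes M_{f_N}$ has only scalar endomorphisms. This is an instance of Voisin's method of spreading cycles over a universal family \cite{voisin}. Let the $f_i$ move on a general curve. To prove $\Lambda^NM_f=0$, it is then enough to find one endomorphism of nonzero trace whose specialisation to $f_1=\dots=f_N$ kills $\Lambda^NM_f$. Now the cohomology of $M_f$ is a local system, say of rank $r$, and the theorem of Frenkel, Gaitsgory and Vilonen \cite{fgv,gai} realises it as a Hecke eigenvalue on the moduli stack of vector bundles of rank $r$. As those authors observe, the antisymmetric part of an iterated Hecke functor vanishes when more than $r$ points collide. This vanishing is geometric, so it also holds for motives. Conjecture $\rD$ is used to transport it to $M_f$, and Theorem \ref{t2} follows by degenerating $f$ to an $m$-th power. An induction on the dimension, based on Deligne's gcd theorem, then gives finite-dimensionality over $\bar\F_p$. The rest uses Bondarko's weight structures, as in \cite{wild,ancona}, and the Frobenius argument of Soul\'e, Geisser and Kahn \cite{soule,geisser,kens}.

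\section{Splitting morphisms}\label{s2}

Put $k=\bar\F_p$. In Sections \ref{s2}--\ref{s5}, Chow groups and motives have coefficients in $\bar\Q\subset\Ql$, and $K$ denotes an algebraically closed field of characteristic $p$. The change of coefficients does not affect $\rD(K)$. Varieties are quasi-projective.

For a $K$-variety $S$, let $\DM(S)$ be the category of constructible Beilinson motives \cite{cd}. The realisation $R:\DM(S)\to D^b_c(S,\Ql)$ commutes with the six operations \cite{ayet,cdet}. We ignore Tate twists on $l$-adic sheaves, and write $a_S$ for the structure morphism of $S$. For $X$ smooth projective, $h(X)=a_{X*}\un$ is its Chow motive; we put $\LL=\un(-1)[-2]$. All objects of $\DM(K)$ are dualisable.

We use the Chow weight structure \cite{hebert,borel}. Its objects of weight $0$, which we call \emph{pure}, are the direct summands of finite sums of objects $f_*\un(i)[2i]$, with $f:Y\to S$ projective and $Y$ smooth over $K$. They generate $\DM(S)$, and are stable under proper direct image, smooth inverse image and external product. An object $A$ has weights $\ge 0$ if and only if $\Hom(P,A[i])=0$ for all pure $P$ and all $i>0$. There is then an exact triangle
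\begin{equation}\label{eqw}
A_0\to A\to A_{\ge 1}\by{+1}
\end{equation}
where $A_0$ is pure and $A_{\ge1}$ is a successive extension of objects $P[i]$, with $P$ pure and $i\ge 1$. For $f:Y\to S$ and $g:Z\to S$ projective, with $Y,Z$ smooth and equidimensional, one has
\begin{equation}\label{eqh}
\Hom(f_*\un,g_*\un)=CH_{\dim Z}(Y\times_SZ),
\end{equation}
and composition is that of relative correspondences \cite{jin}.

\begin{lemma}\label{l1} Assume $\rD(K)$. Let $A\in\DM(K)$ have weights $\ge 0$, and let $\alpha:A\to\un$ be such that $H^0(\alpha)\ne 0$. Then $\alpha$ has a section.
\end{lemma}

\begin{proof} The triangle \eqref{eqw} and $\alpha$ are defined over a finitely generated subfield of $K$. The Galois module $H^0(A_{\ge 1})$ has Frobenius weights $\ge 1$, so it has no trivial subquotient. Therefore the restriction of $\alpha$ to $A_0$ is nonzero in cohomology. By $\rD(K)$ it is numerically nonzero, which means that its composition with some morphism $\un\to A_0$ is a nonzero scalar.
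\end{proof}

\begin{lemma}\label{l2} $\rD(k)$ implies $\rD(K)$.
\end{lemma}

\begin{proof} View a homologically nontrivial cycle as a morphism $\alpha:h(X)(i)[2i]\to\un$. It spreads out to $\alpha:\sA=f_*\un(i)[2i]\to\un$ over a smooth connected $k$-variety $S$, with $f$ smooth projective. The complex $R\sA$ is a sum of shifted semisimple local systems \cite{weil2,bbd}, so $R\alpha$ has a section. Hence the composition
\[a_{S*}\sA\to a_{S*}\un\to\un,\]
where the second map is evaluation at a closed point, is nonzero on $H^0$. Its source has weights $\ge 0$. By Lemma \ref{l1} and adjunction, there is $s:\un\to\sA$ such that $\alpha s\in\End(\un_S)=\bar\Q$ equals $1$. Thus $\alpha$ is numerically nonzero over $K$.
\end{proof}

\begin{prop}\label{p1} Assume $\rD(K)$. Let $\sM,\sN$ be pure motives over a $K$-variety $T$, and let $t\in T(K)$. Suppose that $R\sM$ has a direct summand $\sF$ such that the stalk $\sF_t$ has nonzero Euler characteristic, and that some shift of $\sF$ is a direct summand of $R\sN$. Then there is $u\in\End(\sM)$ such that $\tr(u_t)=1$, and $u_y=0$ for every $y\in T(K)$ with $\sN_y=0$.
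\end{prop}

\begin{proof} Put $A=a_{T*}\uHom(\sM,\sN)$ and $B=a_{T*}\uHom(\sN,\sM)$. If $P\in\DM(K)$ is pure, so is $P\boxtimes\sM$, hence
\[\Hom(P,A[i])=\Hom(P\boxtimes\sM,\sN[i])=0\quad(i>0).\]
Thus $A$ has weights $\ge 0$. So does $B$, and therefore $B\otimes A$. Consider
\[\alpha:B\otimes A\by{c}a_{T*}\uEnd(\sM)\to\uEnd(\sM_t)\by{\tr}\un,\]
where $c$ is composition. The hypothesis gives classes $a\in H^j(A)$ and $b\in H^{-j}(B)$ such that $b\circ a$ is a projector of $R\sM$ onto $\sF$. The image of $b\otimes a$ under $H^0(\alpha)$ is $\pm\chi(\sF_t)\ne 0$. By Lemma \ref{l1}, $\alpha$ has a section $s$. Let $u\in\End(\sM)$ correspond to $cs$. Then $\tr(u_t)=1$. Restriction to $y$ is compatible with composition, so $u_y:\un\to\uEnd(\sM_y)$ factors through
\[\uHom(\sN_y,\sM_y)\otimes\uHom(\sM_y,\sN_y),\]
which is $0$ if $\sN_y=0$.
\end{proof}

\section{Hecke eigensheaves}\label{s3}

\begin{defn} A complex on a $K$-variety $S$ is \emph{geometric} if it lies in the thick subcategory of $D^b_c(S,\Ql)$ generated by the image of $R$.
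\end{defn}

\begin{lemma}\label{l3} a) A complex is geometric if and only if each of its simple perverse constituents is, up to shift, a direct summand of the realisation of a pure motive.\\
b) Geometric complexes are stable under $f^*$, $f_!$, $\otimes$ and intermediate extension.\\
c) A semisimple perverse sheaf is geometric if its inverse image under a smooth surjection $S'\to S$ is geometric.
\end{lemma}

\begin{proof} The condition in a) defines a thick subcategory consisting of geometric complexes. It contains the realisations of pure motives by the decomposition theorem \cite{bbd}, and pure motives generate $\DM(S)$. This proves a). In b), the first three operations commute with $R$, and $j_{!*}\sF$ is a quotient of ${}^pH^0(j_!\sF)$. In c) we may assume that the sheaf is simple, hence the intermediate extension of a shifted local system $E$ on a smooth subvariety $Z$. After shrinking $Z$, there is a finite \'etale cover $\phi:Z'\to Z$ which maps to $S'$ over $S$. Then $E$ is a direct summand of the geometric sheaf $\phi_*\phi^*E$, and we apply b).
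\end{proof}

Let $C$ be a smooth connected projective curve of genus $\ge 2$ over $K$, let $r,N\ge 1$, and let $\Bun$ be the stack of vector bundles of rank $r$ on $C$. Let $\Mod$ classify the inclusions $\sV\subset\sV'$ of such bundles with quotient of length $N$. Let $\widetilde\Mod$ classify in addition a complete flag of subsheaves of $\sV'/\sV$. We have morphisms
\[\pi:\widetilde\Mod\to\Mod,\qquad \eta:\Mod\to\Bun,\qquad\rho:\Mod\to C^{(N)}\times\Bun,\]
where $\eta$ records $\sV'$, and $\rho$ records the divisor of $\sV'/\sV$ and $\sV$. Both stacks are smooth and projective over $\Bun$, through $\sV$ as well as through $\sV'$. The map $\pi$ is small, and it is an $\fS_N$-torsor above the reduced divisors. So $\fS_N$ acts on $\pi_*\Ql$; this is the Springer action. Write $\sym:C^N\to C^{(N)}$ for the quotient map. For a subgroup $W\subseteq\fS_N$ put
\[\epsilon_W=\frac1{|W|}\sum_{\sigma\in W}\sgn(\sigma)\sigma,\qquad\epsilon=\epsilon_{\fS_N}.\]

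The following theorem completes work of Drinfeld and Laumon. It is Conjecture 1.3 of \cite{fgv}, which is reduced there to a vanishing statement proved in \cite{gai}. The form \eqref{eqhecke} of the Hecke property is the one given in the proof of \cite[Prop. 1.5]{fgv}.

\begin{thm}[Frenkel--Gaitsgory--Vilonen, Gaitsgory]\label{tfgv} Let $E$ be an irreducible $\Ql$-local system of rank $r$ on $C$. There is a perverse sheaf $\Aut_E$ on $\Bun$, simple on each connected component, with $\fS_N$-equivariant isomorphisms, up to shift,
\begin{equation}\label{eqhecke}
\rho_*(\pi_*\Ql\otimes\eta^*\Aut_E)\simeq\sym_*(E^{\boxtimes N})\boxtimes\Aut_E.
\end{equation}
\end{thm}

\begin{lemma}\label{l4} Suppose that $E$ is geometric. Let $S$ be a variety with a smooth morphism to the component $\Bun^d$ of bundles of degree $d\gg0$. Then the inverse image of $\Aut_E$ on $S$ is geometric.
\end{lemma}

\begin{proof} We recall the construction \cite[\S\S 3.1, 6]{fgv}. For $d\gg 0$, $\Aut_E$ is the intermediate extension of its restriction to a certain open substack of $\Bun^d$. Above this substack, the stack of pairs $(\sV,\Omega_C^{\otimes r-1}\inj\sV)$ is smooth and surjective, and the inverse image of $\Aut_E$ on it is a shift of
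\[\tilde\nu_!(\alpha^*\mathcal{L}_E\otimes\mathrm{ev}^*\mathcal{I}_\psi).\]
Here $\tilde\nu$ is representable, $\mathcal{I}_\psi$ is an Artin--Schreier sheaf, and $\mathcal{L}_E$ is Laumon's sheaf on the stack of torsion sheaves. The sheaf $\mathcal{I}_\psi$ is a summand of a finite direct image of $\Ql$. The sheaf $\mathcal{L}_E$ is a summand of the direct image, under a representable proper map, of an inverse image of an external power of $E$. By base change and Lemma \ref{l3} b), the displayed complex becomes geometric on any variety. We conclude by Lemma \ref{l3} c) and b).
\end{proof}

The next proposition replaces the antisymmetric part of the left side of \eqref{eqhecke} by a motive. It is unconditional. The point to watch is that this motive must be pure.

\begin{prop}\label{p2} Let $E$ be a geometric irreducible local system of rank $r$ on $C$. There are a variety $\Sigma$, a simple perverse sheaf $\sG$ on $\Sigma$, and pure motives $\sB\in\DM(\Sigma)$ and $\sN\in\DM(C^{(N)}\times\Sigma)$ with the following properties.\\
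a) Up to shifts, $\sG$ is a direct summand of $R\sB$, and $\epsilon\sym_*(E^{\boxtimes N})\boxtimes\sG$ is a direct summand of $R\sN$.\\
b) $\sN_{(y,s)}=0$ whenever the divisor $y$ has a point of multiplicity $>r$.
\end{prop}

\begin{proof} Choose $d\gg 0$ and a smooth morphism $S_0\to\Bun^d$ meeting the support of $\Aut_E$, with $S_0$ affine and connected. Let $Q$ and $\tilde Q$ be the base changes of $\Mod$ and $\widetilde\Mod$ to $S_0$, through $\sV$. They are smooth and projective over $S_0$. We keep the letters $\pi,\eta,\rho$ for the induced maps. Both $\eta:Q\to\Bun$ and $\eta\pi$ are smooth.

\emph{Step 1: the Springer motive.} Let $\sS=\pi_*\un\in\DM(Q)$. By \eqref{eqh}, $\End(\sS)=CH_{\dim Q}(\tilde Q\times_Q\tilde Q)$. As $\pi$ is small, this algebra does not change when $Q$ is replaced by a dense open subset. So $\fS_N$ acts on $\sS$, lifting the Springer action. We claim that $\epsilon\sS$ vanishes on the closed subset $Q'$ where $\sT=\sV'/\sV$ has length $>r$ at some point of $C$.

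This may be checked at geometric points. The stalk of $\sS$ is the cohomological motive of the variety of complete flags in $\sT$. That variety is a disjoint union of products of Springer fibres of type $A$, so it is paved by affine spaces \cite{spal}. The stalk is thus a sum of powers of $\LL$, and a direct summand of it vanishes if its realisation does. By Springer theory \cite{bm}, the sign character occurs in this realisation only if $\sT$ is a direct sum of sheaves of length $1$. This is impossible on $Q'$, because the stalks of $\sT$ are generated by $r$ elements. The claim follows.

\emph{Step 2: lifting $\eta$ to a variety.} Let $\sV'$ be the universal bundle on $C\times Q$. Choose a line bundle $\sO_C(1)$ so ample that all fibres of $\sV'(1)$ over $Q$ are globally generated and have no $H^1$. Let $\sH$ be the direct image of $\sV'(1)$ on $Q$, a vector bundle. Choose a line bundle $\lambda$ on $Q$ such that $\sH\otimes\lambda$ is generated by a space $\Gamma$ of global sections, of finite dimension $\nu$. Let $G\subset\Gamma^\nu$ be the variety of bases of $\Gamma$, and let $\eta_\lambda:Q\to\Bun$ classify $\sV'\otimes\lambda$.

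Let $S$ be the open subscheme of the Quot scheme which parametrises the locally free quotients $\sW$ of $\sO_C(-1)^\nu$ of rank $r$ and degree $d+N$ with $H^1(C,\sW(1))=0$. Over an open substack of $\Bun$, the variety $S$ is open in the vector bundle with fibre $H^0(C,\sW(1))^\nu$. A basis of $\Gamma$ presents $\sV'\otimes\lambda$ as a family of such quotients. This defines
\[g:Q\times G\to S\]
above $\eta_\lambda$. The induced map $Q\times G\to Q\times_{\Bun}S$ is smooth, since it is the restriction to open subsets of the surjection of vector bundles $Q\times\Gamma^\nu\to(\sH\otimes\lambda)^\nu$. As $\eta_\lambda$ is locally isomorphic to $\eta$, the map $\eta_\lambda\pi$ is smooth. Hence
\begin{equation}\label{eqsm}
g\circ(\pi\times 1):\tilde Q\times G\to S\quad\text{is smooth.}
\end{equation}
Moreover $\eta_\lambda^*\Aut_E\simeq\eta^*\Aut_E$. Indeed, these shifted perverse sheaves become isomorphic on the $\G_m$-torsor attached to $\lambda$, and inverse image along this torsor is fully faithful on perverse sheaves \cite[Prop. 4.2.5]{bbd}.

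\emph{Step 3: the motives.} The inverse image of $\Aut_E$ on $S$ is a shifted perverse sheaf, simple or zero. By Lemmas \ref{l4} and \ref{l3} a), it is up to shift a summand of $R\sA$ for some pure $\sA\in\DM(S)$. Put $\Sigma=S_0\times G$ and
\[\sN=(\rho\times 1_G)_*\big((\epsilon\sS\boxtimes\un_G)\otimes g^*\sA\big).\]
By the projection formula, $\sN$ is a summand of $(\rho\pi\times1)_*(\pi\times 1)^*g^*\sA$, which is pure by \eqref{eqsm}. Step 1 and proper base change give b). Let $\sG$ be a simple summand of the shifted inverse image of $\Aut_E$ on $\Sigma$. Lemmas \ref{l4} and \ref{l3} a) provide $\sB$, and the rest of a) follows from \eqref{eqhecke}.
\end{proof}

\begin{thm}\label{t3} Assume $\rD(K)$. Let $C^\circ\subseteq C$ be a dense open subset, $f:\sY\to C^\circ$ a smooth projective morphism and $M$ a direct summand of $f_*\un$. Suppose that $RM=E[-n]$, where $n$ is even and $E$ is a local system of rank $r\ge 1$ which extends to $C$. For every $N$, there is $v\in\End(M^{\boxtimes N})$ of trace $1$ such that
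\[v_x\circ\epsilon_{W_x}=0\]
for every $x\in(C^\circ)^N(K)$ in which some coordinate is repeated more than $r$ times. Here $W_x\subseteq\fS_N$ is the stabiliser of $x$.
\end{thm}

\begin{proof} The local system $E$ is semisimple. Let $E_1$ be an irreducible summand of its extension to $C$. It is geometric and of rank $\le r$; apply Proposition \ref{p2} to it. Put $T=(C^\circ)^{(N)}$ and $\sM=\epsilon\sym_*(M^{\boxtimes N})$, a pure motive over $T$. As $n$ is even, $\epsilon\sym_*(E_1^{\boxtimes N})$ is a summand of $R\sM$ up to shift.

Let $t\in T(K)$ be a reduced divisor, and let $s\in\Sigma(K)$ be a general point of the support of $\sG$, so that $\chi(\sG_s)\ne 0$. Apply Proposition \ref{p1} to $\sM\boxtimes\sB$ and $\sN$ over $T\times\Sigma$, at the point $(t,s)$. Restrict the resulting endomorphism to $T\times\{s\}$, and take its partial trace over the dualisable object $\sB_s$. We obtain $u\in\End(\sM)$ with $\tr(u_t)=1$, and with $u_y=0$ if $y$ has a point of multiplicity $>r$.

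View $u$ as an endomorphism of $\sym_*(M^{\boxtimes N})$ satisfying $u=\epsilon u\epsilon$. By \eqref{eqh} it is given by a cycle on $\sY^N\times_T\sY^N$. This scheme is the union of the translates of $\sY^N\times_{(C^\circ)^N}\sY^N$ under $\fS_N$, acting on one factor. Therefore
\[u=\sum_\sigma\sym_*(u_\sigma)\circ\sigma,\qquad u_\sigma\in\End(M^{\boxtimes N}).\]
Let $v$ be the average of the $\fS_N$-conjugates of $\sum\sgn(\sigma)u_\sigma$. Then
\[u=\epsilon u\epsilon=\epsilon\sym_*(v)\epsilon=\sym_*(v)\epsilon.\]
The stalk of $\sym_*(M^{\boxtimes N})$ at $y$ is the sum of the stalks of $M^{\boxtimes N}$ at the points $x$ above $y$, and the diagonal block of $u_y$ at $x$ is $\frac{|W_x|}{N!}v_x\epsilon_{W_x}$. This gives the vanishing. The number $\tr(v_x)$ does not depend on $x$, and taking $y=t$ shows that it is $1$.
\end{proof}

\section{Cyclic covers}\label{s4}

We prove Theorem \ref{t2}. Until the last paragraph of this section, $n$ is even. Let $m=2$ if $p\ne 2$ and $m=3$ if $p=2$, and fix a nontrivial character $\chi$ of $\mu_m$. Write $U=\{g\ne 0\}$, where $g$ is a section of a very ample line bundle $L$, and put $V=H^0(X,L^m)$. For $f\in V$, let $Y_f$ be the hypersurface $z^m=f$ in the total space of $L$. The group $\mu_m$ acts on it through $z$. Let $e$ be the projector attached to $\chi$. When the divisor of $f$ is smooth, put $M_f=e\,h(Y_f)$.

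The cohomology of $M_f$ is that of a Kummer sheaf on the affine variety $\{f\ne0\}$, with or without compact supports. So it is concentrated in degree $n$, and its dimension $r$ is the Euler characteristic of $\{f\ne 0\}$. If $L$ is replaced by $L^a$, this is a polynomial of degree $n$ in $a$. Replacing $L$ and $g$ by powers, we may thus assume $r\ge 1$.

\begin{lemma}\label{l5} Let $(f_1,\dots,f_N)$ be the generic point of $V^N$. Every endomorphism of the Chow motive $M_{f_1}\otimes\dots\otimes M_{f_N}$ over $k(V^N)$ is a scalar.
\end{lemma}

\begin{proof} Let $\sY\to V$ be the universal family. It is an affine bundle over the total space of $L$, hence irreducible. Put $Z=\sY\times_V\sY$. The part $Z'$ of $Z$ above the diagonal $\Delta\subset X^2$ is the union of the graphs of the elements of $\mu_m$. Since $L^m$ separates points, $Z-Z'$ is an affine bundle over the total space of the vector bundle $\mathrm{pr}_1^*L\oplus\mathrm{pr}_2^*L$ on $X^2-\Delta$. So, for any variety $W$, all cycle classes on $W\times(Z-Z')$ come from $W\times(X^2-\Delta)$, and $\mu_m^2$ acts trivially on them. By localisation, each class in $e\circ CH_j(W\times Z)\circ e$ has the form $e\circ\delta_*\gamma\circ e$, where $\gamma\in CH_j(W\times\sY)$ and $\delta:\sY\to Z$ is the diagonal.

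Apply this to the $N$ factors of $Z^N$ in turn, with $j=\dim\sY^N$. As $\sY^N$ is irreducible, $e^{\otimes N}\circ CH_j(Z^N)\circ e^{\otimes N}$ is spanned by $e^{\otimes N}$. This space maps onto the endomorphism ring of the generic fibre.
\end{proof}

Put $N=mr+1$, and choose a multiple $b\ge N$ of $m$. Let $(f_0,\dots,f_b)$ be the generic point of $V^{b+1}$, let $K_0$ be the perfect closure of $k(V^{b+1})$, and let $K=\bar K_0$. Put
\[f(t)=f_0+f_1t+\dots+f_bt^b.\]
Choose a squarefree $h\in K_0[t]$ of degree $\ge 5$ with $h(0)\ne0$, which vanishes at all $t$ such that $Y_{f(t)}$ is singular. The $M_{f(t)}$ form a motive $M$ over $B=\A^1-\{h=0\}$. Over $K$ its realisation is $E[-n]$, with $E$ a local system of rank $r$. Let $C\to\PP^1$ be the smooth projective cyclic cover $w^m=h(t)$, and let $C^\circ$ be the inverse image of $B$. The genus of $C$ is at least $2$.

\begin{lemma}\label{l6} The inverse image of $E$ on $C^\circ_K$ extends to a local system on $C_K$.
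\end{lemma}

\begin{proof} Since $m$ divides $b$, the family extends smoothly to $t=\infty$, with fibre $Y_{f_b}$. Let $(x,t_0)$ be such that $f(t_0)$ vanishes to order $\ge2$ at $x$. We claim that the Hessian of $f(t_0)$ at $x$ is nondegenerate and that $f'(t_0)$ does not vanish at $x$. Indeed, $L^m$ separates $2$-jets and $n$ is even. So for a fixed $(x,t_0)\in X\times\A^1$, the families $f(t)$ with a singular point there which violates the claim have codimension $n+2>\dim(X\times\A^1)$.

By the Morse lemma \cite[Exp. XV, \S1.3]{sga7}, the family $Y_{f(t)}$ is therefore given \'etale locally at each singular point by
\[\tau=z^m-\sum_{i=1}^{n/2}x_ix_{i+n/2},\]
where $\tau$ is a uniformiser at $t_0$. By the Thom--Sebastiani theorem \cite{illusie}, its vanishing cycles are those of $\tau=z^m$, up to twist and shift. Thus the inertia group $I$ at $t_0$ acts on their $\chi$-part through a nontrivial character $\theta$ of its tame quotient $\mu_m$, the same at all singular points of the fibre. The exact sequence of vanishing cycles shows that $E$, as a representation of $I$, is an extension of a multiple of $\theta$ by a trivial representation. The extension splits because $H^1(I,\theta^{-1})=0$. So $I$ acts through $\mu_m$, and this ramification disappears on $C$.
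\end{proof}

\begin{prop}\label{p3} Assume $\rD(k)$. Then $\Lambda^NM_f=0$ for the generic point $f$ of $V$.
\end{prop}

\begin{proof} By Lemmas \ref{l2} and \ref{l6}, Theorem \ref{t3} applies to the inverse image of $M$ on $C^\circ_K$. Let $v$ be the endomorphism it provides. Let $x\in(C^\circ)^N(K)$ lie above $0=(0,\dots,0)\in B^N$. The stalk of $M^{\boxtimes N}$ at $x$ is $M_{f_0}^{\otimes N}$. The coordinates of $x$ take at most $m$ values, so one of them is repeated more than $r$ times. Since $\epsilon=\epsilon_{W_x}\epsilon$, we get
\begin{equation}\label{eqv}
\tr(v)=1,\qquad v_x\circ\epsilon=0\quad\text{for all $x$ above }0.
\end{equation}

The group $\mu_m^N\times\Gal(K/K_0)$ acts on the relative correspondences over $(C^\circ_K)^N$. It has finite orbits and preserves the conditions \eqref{eqv}. After averaging, we may therefore assume that $v$ comes from a relative correspondence over $B^N$, defined over $K_0$.

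Let $t_1,\dots,t_N$ be the coordinates on $B^N$. By Vandermonde's determinant, $(f(t_1),\dots,f(t_N))$ is a generic point of $V^N$, and $K_0(t_1,\dots,t_N)$ is a purely inseparable extension of a purely transcendental extension of its field of definition. Such extensions do not change Chow groups with our coefficients. By Lemma \ref{l5}, $v$ is a scalar $c$ at the generic point of $B^N$, and $c\ne0$ because $\tr(v)=1$. By specialisation \cite[\S 20.3]{fulton}, $v_0=c$. So \eqref{eqv} says that $\epsilon$ kills $M_{f_0}^{\otimes N}$ over $K$. Extension of the ground field is injective on Chow groups, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}] First let $n$ be even. Let $f$ be the generic point of $V$, and let $O=k(V)[s]_{(s)}$. Let $W$ be the open subscheme $z\ne 0$ of $Y_{g^m+sf}$. It is smooth over $O$, with special fibre $\mu_m\times U$. The section $g^m+sf$ is again generic in $V$. By Proposition \ref{p3}, the cycle $\epsilon\circ e^{\otimes N}$ is rationally trivial on the generic fibre of $W^N\times_OW^N$. It is a combination of graphs of automorphisms of $W^N$, so the same combination is rationally trivial on the special fibre \cite[\S 20.3]{fulton}. Restrict it to the component $U^N\times U^N$ on which $z=g$ in all $2N$ factors. The graph of $\sigma\circ(\zeta_1,\dots,\zeta_N)$ meets this component only if all $\zeta_j=1$. We obtain $\sum\sgn(\sigma)[\Gamma_\sigma]=0$ over $k(V)$, hence over $k$.

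Now let $n$ be odd, and let $A$ be an elliptic curve. Apply the even case to $U\times(A-\{0\})$. Then the class of $\sum\sgn(\sigma)\Gamma^U_\sigma\times\Gamma^A_\sigma$ on $U^{2N}\times A^{2N}$ is supported on the divisors where one coordinate of $A^{2N}$ is zero. The projector $\varpi=\Delta_A-0\times A-A\times 0$ restricts to zero on $0\times A$ and on $A\times0$, and its trace is $-2$. Intersecting with $\varpi^{\otimes N}$ and pushing forward to $U^{2N}$ gives
\[0=\sum_\sigma\sgn(\sigma)(-2)^{c(\sigma)}[\Gamma_\sigma^U]=(-1)^N\sum_\sigma 2^{c(\sigma)}[\Gamma_\sigma^U],\]
where $c(\sigma)$ is the number of cycles of $\sigma$. Summing the translates of this relation under $\fS_N$, acting on one factor $U^N$, we get $\sum[\Gamma^U_\sigma]=0$.
\end{proof}

\section{Frobenius}\label{s5}

In this section we assume $\rD(k)$. We use the following results of Kimura \cite{kim}. Motives of curves are finite-dimensional. Finite-dimensional motives are stable under sums, summands and tensor products. A homologically trivial endomorphism of such a motive is nilpotent, and every endomorphism of it is algebraic over the coefficient field.

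Let $X$ be a smooth connected projective $k$-variety of dimension $n\ge2$. A smooth ample divisor $i:Y\inj X$ gives morphisms
\[i^*:h(X)\to h(Y),\qquad i_*:h(Y)\otimes\LL\to h(X).\]

\begin{lemma}\label{l7} Let $g\in\End(h(X))$ satisfy $i^*g=0$ and $gi_*=0$. Then $g$ is algebraic over $\bar\Q$. In the resulting decomposition of $h(X)$ into a summand on which $g$ is invertible and one on which it is nilpotent, the first summand is finite-dimensional.
\end{lemma}

\begin{proof} Take $N$ as in Theorem \ref{t2} for $U=X-Y$, and put $\omega=\sum\sgn(\sigma)^{n+1}\sigma\in\End(h(X)^{\otimes N})$. By localisation, $\omega$ is a sum of cycles supported on the $2N$ smooth divisors of $X^N\times X^N$ where one coordinate lies in $Y$. That is,
\[\omega=\sum_{j=1}^N(a_j\circ i_j^*+i_{j*}\circ b_j)\]
for suitable $a_j,b_j$, where $i_j$ denotes $i$ in the $j$-th factor. Composing with $g^{\otimes N}$ on both sides gives $\omega\circ\gamma^{\otimes N}=0$ for $\gamma=g^2$.

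Take the partial trace over the last $N-1$ factors. A permutation $\sigma$ contributes $\pm\gamma^{c_0}\prod_{j\ge 1}\tr(\gamma^{c_j})$, where $c_0$ is the length of its cycle through $1$ and the $c_j$ are the lengths of its other cycles. We obtain a polynomial equation for $\gamma$ with leading term $\pm(N-1)!\,\gamma^N$. So $g$ is algebraic. If $P$ is the summand on which $g$ is invertible, then $\omega$ kills $P^{\otimes N}$. Thus $\Lambda^NP=0$ or $S^NP=0$.
\end{proof}

By the weak and hard Lefschetz theorems \cite{weil2}, the cokernel of $H(i^*)$ is the vanishing cohomology $H_v(Y)\subseteq H^{n-1}(Y)$, and the kernel of $H(i_*)$ is $H_v(Y)(-1)$.

\begin{lemma}[Deligne]\label{l8} Let $X$ be defined over a large enough finite field $\F_q$, and let $\beta\in\bar\Q$. There are $e\ge 1$ and a smooth ample divisor $Y\subset X$ defined over $\F_{q^e}$ such that $\beta^e$ is not an eigenvalue of the $q^e$-Frobenius on $H_v(Y)$.
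\end{lemma}

\begin{proof} We may assume $\beta\neq0$. Choose a sufficiently general Lefschetz pencil $(Y_t)$ of hypersurface sections of large degree; we may suppose it defined over $\F_q$. Let $P(T)$ be the reversed characteristic polynomial of Frobenius on $H^{n-1}(X)$. Consider the polynomials $\prod(1-\alpha_jT)$ such that, for every $e$ and every smooth member $Y_t$ defined over $\F_{q^e}$, the polynomial $\prod(1-\alpha_j^eT)$ divides the one attached to $H^{n-1}(Y_t)$. By the gcd theorem (\cite[Th. 4.5.1]{weil2}, see also \cite{km}), their least common multiple is $P(T)$. Hence $P(T)(1-\beta T)$ is not among them.
\end{proof}

\begin{thm}\label{t4} Assume $\rD(k)$. Then every Chow motive over $k$ is finite-dimensional.
\end{thm}

\begin{proof} We argue by induction on $n=\dim X$, and may assume $n\ge 2$. Choose a smooth ample divisor $Y$, and a finite field $\F_q$ over which $X$ and $Y$ are defined and Lemma \ref{l8} holds. Let $F$ denote the Frobenius endomorphism of motives defined over $\F_q$. It commutes with $i^*$ and $i_*$. By induction, some nonconstant polynomial $\Pi$ satisfies $\Pi(F)=0$ on $h(Y)$ and on $h(Y)\otimes\LL$. Lemma \ref{l7} applies to $\Pi(F)\in\End(h(X))$. So $F$ is algebraic on $h(X)$, and
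\[h(X)=\bigoplus_{\mu\in\bar\Q}h(X)_\mu,\]
a finite sum, with $F-\mu$ nilpotent on $h(X)_\mu$.

Fix $\mu$; we now change $Y$. The eigenvalues of Frobenius on vanishing cohomology have weight $n-1$, and at most one of $\mu$ and $\mu/q$ has this weight. Apply Lemma \ref{l8} to that one, if there is one, and replace $q,F,\mu$ by their $e$-th powers. This can only enlarge $h(X)_\mu$. We may thus assume that neither $\mu$ nor $\mu/q$ is an eigenvalue of $F$ on $H_v(Y)$. Consider
\[i^*:h(X)_\mu\to h(Y)_\mu,\qquad i_*:(h(Y)\otimes\LL)_\mu\to h(X)_\mu.\]
The first map is surjective in cohomology and the second is injective. By $\rD(k)$ and Jannsen's theorem \cite{jannsen}, homological motives form a semisimple abelian category. So modulo homological equivalence, $i^*$ has a right inverse $s$ and $i_*$ has a left inverse $s'$. As $h(Y)$ is finite-dimensional, $i^*s$ and $s'i_*$ are unipotent. After correcting $s$ and $s'$, we have $i^*s=1$ and $s'i_*=1$ modulo rational equivalence. Put
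\[g=(1-si^*)(1-i_*s')\in\End(h(X)_\mu),\]
and extend it by zero to $h(X)$. Then $i^*g=0$ and $gi_*=0$. By Lemma \ref{l7}, $h(X)_\mu=P\oplus P'$ compatibly with $g$, where $P$ is finite-dimensional and $g$ is nilpotent on $P'$. On $h(X)_\mu$ the endomorphism $1-g$ factors through $h(Y)\oplus h(Y)\otimes\LL$, and it is invertible on $P'$. So $P'$ is a summand of this finite-dimensional motive.
\end{proof}

\section{Proof of Theorem \ref{t0}}\label{s6}

From now on the coefficients are rational.

\begin{prop}\label{p4} Assume $\rD(k)$. Let $K$ be any field of characteristic $p$, let $M\in\DM(K)$, and let $f\in\End(M)$ act as zero on $H^*(M)$. Then $f$ is nilpotent.
\end{prop}

\begin{proof} Suppose first that $K=k$. Let $t(M)$ be the weight complex of $M$, a bounded complex of Chow motives \cite{bow,borel}. The weight spectral sequence
\[E_1^{a,b}=H^b(t(M)^a)\Rightarrow H^{a+b}(M)\]
degenerates at $E_2$, because everything is defined over a finite field and $E_1^{a,b}$ has Frobenius weight $b$. So $t(f)$ acts as zero on $E_2$. As homological motives are semisimple, $t(f)$ is null-homotopic modulo homological equivalence. Lifting a homotopy, we see that $t(f)$ is homotopic to a chain map with homologically trivial components. By Theorem \ref{t4}, this map is nilpotent. The kernel of $\End(M)\to\End(t(M))$ is a nilpotent ideal \cite[Th. 3.3.1]{bow}, so $f$ is nilpotent.

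In general, extension of the ground field is faithful, so we may assume $K$ algebraically closed. By continuity \cite{cd}, $(M,f)$ comes from a pair $(\sM,f)$ over an integral $k$-variety $S$, through a dominant morphism $\Spec K\to S$. After shrinking $S$, $f$ acts as zero on the cohomology sheaves of $R\sM$. Replacing $f$ by a power, we may assume $Rf=0$. Left multiplication by $f$ is then an endomorphism of $a_{S*}\uEnd(\sM)\in\DM(k)$ with zero realisation. It is nilpotent by the first case. Applying it to $1\in\End(\sM)=\Hom(\un,a_{S*}\uEnd(\sM))$, we find that $f$ is nilpotent.
\end{proof}

\begin{prop}\label{p5} If $H$ is conservative on $\DM(k)$, then $\rD(k)$ holds.
\end{prop}

\begin{proof} Let $M$ be a Chow motive, and suppose that $\alpha:\un\to M$ is numerically trivial with $H(\alpha)\ne 0$. Let $M'$ be its cone. If $H(M)$ has even dimension $a$ and odd dimension $b$, those of $H(M')$ are $a-1$ and $b$. Let $S_\lambda$ be the Schur functor of the rectangle with $a$ rows and $b+1$ columns, and put $N=a(b+1)$. Then $S_\lambda$ kills $H(M')$ but not $H(M)$ \cite[Cor. 1.9]{deltens}. By conservativity, $S_\lambda M'=0$.

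The inclusion of $P=S_\lambda M$ in $M^{\otimes N}$ therefore lifts to the fibre $\Phi$ of $M^{\otimes N}\to M'^{\otimes N}$. The tensor product filtration of $M'^{\otimes N}$ gives a morphism $\bigoplus_{j=1}^NM^{\otimes N-1}\to\Phi$ whose cone has weights $\ge 1$, and whose $j$-th component maps to $M^{\otimes N}$ by inserting $\alpha$ in the $j$-th place. As $P$ is pure, its inclusion in $M^{\otimes N}$ factors through this sum. Numerically trivial morphisms form a tensor ideal, so $1_P$ is numerically trivial. The K\"unneth projectors are algebraic over $k$ \cite{km}. Pairing them with $1_P$ gives $H^i(P)=0$ for all $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0}] The implication (iii) $\Rightarrow$ (ii) is trivial, and (ii) $\Rightarrow$ (i) is Proposition \ref{p5}. Assume (i). Proposition \ref{p4} gives nilpotence. Applied to the identity, it gives conservativity.

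Let $X$ be smooth projective over $K$. By Lemma \ref{l2}, $\rD(\bar K)$ holds. Hence the K\"unneth projectors of $X$ are algebraic over $\bar K$ \cite[\S5.4]{andre}, and by averaging also over $K$. The kernel of $H$ on $\End(h(X))$ is a nil ideal, so the sum of the even projectors lifts to an idempotent. This gives $h(X)=M^+\oplus M^-$, with cohomology in even and odd degrees respectively. For large $N$, the motives $\Lambda^NM^+$ and $S^NM^-$ have zero realisation, and therefore vanish.
\end{proof}

\section{The $l$-adic norm residue map}\label{s7}

We assume $\rD(k)$. Let $X$ be smooth projective of pure dimension $d$ over $\F_q$. By Theorem \ref{t0}, Frobenius is algebraic on $h(X)\in\DM(\F_q)$. Let $h(X)_{q^n}$ be its generalised eigenspace for $q^n$. Frobenius acts on $H^i(X,\Q(n))$ as $q^n$ \cite{soule,geisser}, so
\begin{equation}\label{eqf}
H^i(X,\Q(n))=\Hom(\un,h(X)_{q^n}(n)[i]).
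\end{equation}

\begin{thm}\label{t5} We have $H^*(X,\Q(n))=0$ for $n>d$. For $0\le j\le d/2$ and all $i$, the $(d-2j)$-th power of an ample class induces an isomorphism
\[H^i(X,\Q(j))\iso H^{i+2d-4j}(X,\Q(d-j)).\]
\end{thm}

\begin{proof} By the Weil conjectures, the cohomology of $h(X)_{q^n}$ lies in degree $2n$. It is zero if $n>d$. By hard Lefschetz, the power of the ample class
\[h(X)_{q^j}\otimes\LL^{d-2j}\to h(X)_{q^{d-j}}\]
is bijective in cohomology. Both assertions now follow from conservativity and \eqref{eqf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}] a) For $j\le 1$, we have $H^i(X,\Q(j))=0$ if $i\ne 2j$, and $CH^j(X)\otimes\Q_l$ injects into geometric cohomology. This is because the units of $X$ and the rational points of its Picard variety form finite groups. If $2\le n\le d$, then $j=d-n\le 1$, and Theorem \ref{t5} and hard Lefschetz carry both properties over to weight $n$. Then $\rD(k)$ identifies rational and numerical equivalence. If $n>d$ all the groups vanish.

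b) We first work with rational coefficients. If $X'\to X$ is an alteration between smooth varieties, the motive of $X$ is a summand of that of $X'$. By de Jong's theorem \cite[Th. 4.1]{dj}, we may thus assume that $X$ is the complement of a strict normal crossing divisor $\bigcup Z_i$ in a smooth projective variety $Z_\emptyset$. Put $Z_J=\bigcap_{i\in J}Z_i$, and consider the Gysin spectral sequence
\[E_1^{-j,b}=\bigoplus_{|J|=j}H^{b-2j}(Z_J,\Q(n-j))\Rightarrow H^{b-j}(X,\Q(n)).\]
Since $n-j\ge\dim Z_J-1$, part a) shows that $E_1^{-j,b}=0$ unless $b=2n$ and $j\le n$. If $n>d$, all terms vanish by Theorem \ref{t5}. This gives the vanishing statements, and
\[H^n(X,\Q(n))=\Ker\Big(\bigoplus_{|J|=n}CH^0(Z_J)_\Q\to\bigoplus_{|J|=n-1}CH^1(Z_J)_\Q\Big).\]
The same spectral sequence in continuous cohomology is computed in \cite[Cor. 2.2]{kahn}. It shows that $H^i_\cont(X,\Q_l(n))=0$ for $i<n$, and that $H^n_\cont(X,\Q_l(n))$ is the kernel of
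\[\bigoplus_{|J|=n}H^0_\cont(Z_J,\Q_l)\to\bigoplus_{|J|=n-1}H^2_\cont(Z_J,\Q_l(1)).\]
With $\Q_l$-coefficients, the cycle map is bijective on $CH^0$ and injective on $CH^1$. So the two kernels agree, and the map in b) is rationally bijective.

We pass to integral coefficients as in \cite[\S 6]{kahn}. The cone $\Gamma$ of
\[R\Gamma_{\text{\rm\'et}}(X,\Z(n))\otimes\Z_l\to R\Gamma_\cont(X,\Z_l(n))\]
has uniquely divisible cohomology, since this map is an isomorphism modulo $l$ \cite[\S 3]{kcycle}. The long exact sequence tensored with $\Q$ then gives $H^{n-1}(\Gamma)=0$. So the map is injective on $H^n$. Its cokernel on $H^n$ is torsion and embeds in $H^n(\Gamma)$, so it is zero. Finally, motivic and \'etale motivic cohomology agree in bidegree $(n,n)$ after tensoring with $\Z_l$ \cite{voe}.

c) Take the limit of b) over the open subsets of $X$, and use $K_n^M(F)=H^n(F,\Z(n))$.
\end{proof}

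\begin{rk} By b), the complex $\Q(n)$ on $X$ reduces to $\sK_n^M\otimes\Q[-n]$. So, under $\rD(k)$, we have $H^0(X,\sK_n^M)\otimes\Q=0$ for $X$ smooth projective and $n\ge\max(d-1,1)$. This is the vanishing asked for in \cite[\S7]{kahn}.

We have proved surjectivity in b) directly, rather than quoting \cite[Th. 1.1]{kahn}. The exact sequence of Proposition 4.8 in the arXiv version of that paper requires the higher differentials of its spectral sequence to vanish, and we could not verify this unconditionally. For $n=2$, the differential in question takes values in $H^1(Z_\emptyset,\sK_2)\otimes\Q_l$.
\end{rk}

\begin{proof}[Proof of Corollary \ref{c0}] The hypothesis implies $\rD(k)$ \cite[Th. 2.9]{tate}, so Theorem \ref{t0} applies. We then argue as in \cite{kens}. For $X$ smooth projective, the order $\rho$ of the pole at $s=n$ is the dimension of $H(h(X)_{q^n})$. Choose $\rho$ numerically independent cycles of codimension $n$. They define a morphism $(\LL^n)^{\oplus\rho}\to h(X)_{q^n}$ which is bijective in cohomology, hence an isomorphism. By \eqref{eqf}, Theorem \ref{t1} a) holds for all $n$. The proofs of b) and c) used the bound on $n$ only through a).
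\end{proof}

\end{document}
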